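\documentclass[10pt]{amsart}
\usepackage[a4paper, total={6in,8in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\abar}{\overline{a}}
\newcommand{\bbar}{\overline{b}}
\newcommand{\cbar}{\overline{c}}
\newcommand{\gbar}{\overline{\gamma}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\jxv}{\langle x,v\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\itx}{\int_{tx}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Div}{div}
\newcommand{\proofpart}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\nobreak\smallskip}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
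\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\title[The energy-subcritical Landau-Fermi-Dirac equation]{Global classical solutions to the Landau-Fermi-Dirac equation in the energy-subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct global classical solutions to the non-homogeneous Landau-Fermi-Dirac (LFD) equation in $\R^3$, for initial data of arbitrary size and for every potential $-3<\gamma<-1/3$.
The upper limit is the exponent at which the kinetic energy becomes critical for the scaling of the equation.
Such solutions were known for the Coulomb potential $\gamma=-3$, where the Pauli bound alone controls the collision frequency.

We propagate velocity moments through a dispersive estimate based on compensated integrability, and turn them into pointwise bounds by a De Giorgi iteration that needs no lower bound on the density.
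The main obstacle is saturation: fast particles in fully occupied states are deflected by collisions, but they are not slowed down.
We show that such particles force entropy production, either among themselves or in the slow matter that they cross.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In kinetic theory, the state of a gas is a density $f=f(t,x,v)$ of particles with position $x$ and velocity $v$.
When grazing collisions dominate, this density evolves according to the Landau equation.
If the particles are fermions, a collision can only send them to states that are not yet occupied, and the model becomes the Landau-Fermi-Dirac (LFD) equation.
We study its Cauchy problem for $x,v\in\R^3$,
\begin{equation}\label{eq:lfd}
\begin{cases}
\displaystyle \partial_t f+v\cdot\nabla_x f=\Div_v\int a(v-v_*)\Big(f_*(1-\delta f_*)\nabla_v f-f(1-\delta f)\nabla_{v_*}f_*\Big)\,dv_*,\\
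f|_{t=0}=f_0 .
\end{cases}
\end{equation}
Here $f_*=f(t,x,v_*)$, the parameter $\delta>0$ measures the quantum effects, and
\[
a(z)=|z|^{\gamma+2}\,\Pi(z),\qquad \Pi(z)=I-\frac{z\otimes z}{|z|^2}.
\]
The value $\gamma=-3$ corresponds to the Coulomb potential, and potentials with $\gamma<0$ are called soft.
The equation conserves mass, momentum, kinetic energy and moment of inertia.
It also preserves the \emph{Pauli bound} $0\le f\le1/\delta$.

For the classical Landau equation ($\delta=0$), general data are only known to generate renormalized solutions with a defect measure \cite{lions,villani}.
Classical solutions exist for short times, and they can be continued under conditions that the conservation laws do not supply \cite{hst,ghs}.
Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{blowup} showed that they may blow up when $\gamma\in(\sqrt3,2]$.
In their example $f$ stays bounded while the density implodes, so an $L^\infty$ bound does not by itself prevent singularities.

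The Cauchy theory for fermions begins with the work of Dolbeault \cite{dolbeault} on the Boltzmann equation with an integrable kernel.
The homogeneous LFD equation was solved by Bagland \cite{bagland} for hard potentials, by Alonso, Bagland, Desvillettes and Lods \cite{abdl} for moderately soft potentials, and by Golding, Gualdani and Zamponi \cite{ggz} for the Coulomb potential.
In the non-homogeneous case, Sampaio \cite{sampaio} constructed global weak solutions for the Coulomb potential and non-saturated data.
For $-3<\gamma<-2$ he obtained solutions of a modified equation, in which collisions are switched off on a saturated set.

More recently, Golding and Henderson \cite{gh} proved that the Coulomb LFD equation has global smooth solutions for large data on the torus.
Their key estimate is a comparison argument that propagates pointwise decay in $v$.
They observe that for $\gamma>-3$ it requires a bound on $\jv^{3+\gamma}f$, which the Pauli principle does not give, and they ask for which $\gamma$ global regularity holds.

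Scaling indicates how far the conservation laws can be expected to reach.
The transformation
\[
f_\lambda(t,x,v)=f(\lambda^{3+\gamma}t,\ \lambda^{2+\gamma}x,\ v/\lambda)
\]
preserves both \eqref{eq:lfd} and the Pauli bound, and $\lambda\to\infty$ describes a cloud of faster and faster particles.
It multiplies the mass by $\lambda^{-3-3\gamma}$ and the energy by $\lambda^{-1-3\gamma}$.
Hence the mass is subcritical only for $\gamma<-1$, and the energy is subcritical exactly for $\gamma<-1/3$.
Beyond this value, such a cloud costs arbitrarily little of every conserved quantity.

In this paper, we prove that global classical solutions exist in the whole energy-subcritical range $-3<\gamma<-1/3$.
This is Theorem \ref{thm:existence}, which rests on the a priori estimate of Theorem \ref{thm:apriori}.

\section{Main results}

By rescaling $f$ and $(t,x)$, we may take $\delta=1$.
We write $F=f(1-f)$, $z=v-v_*$ and $\cT=\partial_t+v\cdot\nabla_x$.
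Unlabelled derivatives and convolutions act on $v$, and $\jxv=(1+|x|^2+|v|^2)^{1/2}$.
With
\[
b=\Div a=-2|z|^\gamma z,\qquad \abar=a*F,\qquad \bbar=b*f,\qquad \cbar=-\Div\bbar=2(3+\gamma)|\cdot|^\gamma*f,
\]
the equation takes the two forms
\begin{equation}\label{eq:forms}
\cT f=Q(f)=\Div(\abar\nabla f-\bbar F)=\abar:\nabla^2f+\big(b*F-(1-2f)\bbar\big)\cdot\nabla f+\cbar F .
\end{equation}

\begin{definition}\label{def}
A continuous function $f_0$ on $\R^6$ is an admissible initial datum if $0<f_0<1$ and
\begin{equation}\label{eq:data}
\iint f_0\jxv^2\,dxdv<\infty,\qquad \sup_{x,v}\jv^mf_0<\infty\quad\text{for every }m.
\end{equation}
A classical solution on $[0,T]$ is a continuous function $0<f<1$ on $[0,T]\times\R^6$ with the following properties: $f(0)=f_0$, every $\jv^mf$ is bounded, the derivatives $\nabla f$, $\nabla^2f$, $\cT f$ are continuous for $t>0$, and \eqref{eq:forms} holds.
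\end{definition}

No smallness is assumed, and $f_0$ need not be uniformly separated from $1$.

\begin{theorem}\label{thm:existence}
Let $-3<\gamma<-1/3$ and let $f_0$ be admissible.
There exists a function $f$ on $[0,\infty)\times\R^6$ which is a classical solution of the LFD equation on $[0,T]$ for every $T>0$.
It satisfies, for all $t\ge0$,

1) Strict Pauli bound: $0<f(t)<1$.

2) Decay in velocity: $f(t,x,v)\le C_m(t)\jv^{-m}$ for every $m$, with $C_m$ locally bounded.

3) Conservation laws: $\iint f(t)\varphi\,dxdv$ is constant for $\varphi=1,\ v_i,\ |v|^2,\ |x-tv|^2$.
\end{theorem}

The substance of this result is that implosions cannot occur.

\begin{theorem}\label{thm:apriori}
Let $-3<\gamma<-1/3$ and $T,m>0$.
There is a constant $C$, depending only on $\gamma$, $T$, $m$ and the bounds \eqref{eq:data}, such that every classical solution on an interval $[0,T']\subset[0,T]$ with admissible initial datum satisfies
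\[
f(t,x,v)\le C\jv^{-m}.
\]
\end{theorem}

\begin{remark}\label{rem:classical}
Theorem \ref{thm:apriori} also holds for bounded solutions of the classical Landau equation, with $C$ depending in addition on $\|f\|_{L^\infty}$; see the end of Section \ref{sec:pointwise}.
Thus, for these potentials and finite energy, an unweighted $L^\infty$ bound controls the weighted norm used in the continuation criterion of \cite{ghs}.
\end{remark}

\begin{remark}
We do not reach the critical exponent $\gamma=-1/3$ or the harder potentials.
The proof uses dispersion in the whole space, and it does not apply to the torus.
We do not address uniqueness or higher regularity.
\end{remark}

Let us describe the strategy.
Particles are accelerated to speed $R$ essentially by collisions between particles of comparable speed.
To count these collisions, we use a space-time estimate for the density of such particles.
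It plays the role of the kinetic Strichartz inequalities \cite{cp}, but it follows from Serre's compensated integrability \cite{serre1,serre2} and therefore tolerates a collision term.

The error in this estimate is the deflection of fast particles by slow matter.
For classical particles, deflection comes with a comparable friction, which has a favorable sign; this is the familiar mechanism behind moment bounds \cite{dv}.
For fermions, however, the deflection is proportional to $f$ and the friction only to $f(1-f)$.
Nothing pays for the deflection of saturated particles.

The entropy production of the fast particles does not repair this by itself, because it vanishes when the slow matter is also saturated.
Our main observation is that it cannot be small together with the entropy production of the slow matter.
Indeed, the first involves $|\nabla f|^2F_*/F$ and the second $|\nabla f_*|^2F/F_*$, so the degenerate factors cancel in their geometric mean.
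What remains is a product of perimeters, which can be bounded from below by isoperimetry.

The paper is organized as follows.
In Section \ref{sec:static}, we prove the functional inequalities that express this observation.
In Section \ref{sec:moments}, we combine them with the dispersive estimate to propagate all velocity moments.
Theorem \ref{thm:apriori} is proved in Section \ref{sec:pointwise}, and Theorem \ref{thm:existence} in Section \ref{sec:existence}.

\section{Functional inequalities for saturated distributions}\label{sec:static}

We first fix the notation for the rest of the paper.
The letters $R,S,S'$ denote numbers in $\{1,2,4,\dots\}$.
We set $A_1=\{|v|<2\}$ and $A_R=\{R\le|v|<2R\}$ for $R\ge2$, and $\tilde A_R$ is the union of $A_R$ and the adjacent shells.
Define
\[
\rho_R=\int_{A_R}f\,dv,\qquad n_R=\int_{A_R}F\,dv,\qquad \sigma_R=|A_R\cap\{f>1/2\}|,
\]
so that
\begin{equation}\label{eq:split}
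\rho_R\le2n_R+\sigma_R,\qquad n_R\le\rho_R,\qquad\sigma_R\le2\rho_R,\qquad\rho_R\lesssim R^3 .
\end{equation}
The entropy production in $A_R$ due to the other shells is
\[
D_R=\int_{A_R}\int_{\R^3\setminus\tilde A_R}\frac{F_*}{F}\,|z|^{\gamma+2}\,|\Pi(z)\nabla f|^2\,dv_*dv .
\]
A tilde on any of these quantities denotes its sum over the shells that form $\tilde A_R$.

In this section $f$ depends on $v$ only, and our goal is the following result.

\begin{proposition}\label{prop:static}
There is a constant $L$ such that, for every $f\in C^1(\R^3)$ with $0<f<1$ and every $R\ge LS$,
\begin{equation}\label{eq:static1}
R^\gamma\sigma_Rn_S\lesssim\Big(\frac SR\Big)^{1/2}\Big[R^\gamma\tilde\rho_R^{\,2}+\big(\tilde D_R\,R^\gamma\tilde n_Rn_S\big)^{3/8}\big(R^\gamma\rho_R^2\big)^{1/4}\Big].
\end{equation}
If in addition $\rho_S=\max_{S'\le2R}\rho_{S'}$, then
\begin{equation}\label{eq:static2}
R^\gamma\sigma_R\rho_S\lesssim\Big(\frac SR\Big)^{5/4}\Big(\tilde D_R\sum_{S/2\le S'\le LS}D_{S'}\Big)^{3/8}\big(R^\gamma\rho_R^2\big)^{1/4}.
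\end{equation}
\end{proposition}

We need one inequality for each population.
Slow matter diffuses the fast particles strongly along spheres and weakly across them, which calls for an anisotropic Sobolev inequality.

\begin{lemma}\label{lem:fast}
There is $c_0>0$ such that, if $R\ge4$, $|v_0|\le R/4$, $0<l\le R$ and $\tilde\rho_R\le c_0R^2l$, then
\[
\sigma_R^{2/3}(R^2l)^{1/3}\lesssim\int_{\tilde A_R}\big(l|\nabla f|+|(v-v_0)\times\nabla f|\big)\,dv .
\]
\end{lemma}
\begin{proof}
The set $\{3R/4\le|v-v_0|<9R/4\}$ contains $A_R$ and is contained in $\tilde A_R$.
We parametrize it by $v=v_0+l\tau\omega$, where $(\tau,\omega)$ lies in a cylinder $I\times\mathbb S^2$ with $|I|\ge1$.
Then $dv$ is comparable to $R^2l\,d\tau d\omega$, and
\[
|\partial_\tau U|\le l|\nabla U|,\qquad|\nabla_\omega U|=|(v-v_0)\times\nabla U|.
\]
On the cylinder, $\|U\|_{L^{3/2}}\lesssim\|\nabla_{\tau,\omega}U\|_{L^1}+\|U\|_{L^1}$, with a constant independent of $|I|$.
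We take $U=(4f-1)_+$.
The set $\{U>0\}$ has measure at most $Cc_0$ in the cylinder, so for small $c_0$ the last term is absorbed by H\"older's inequality.
Since $U\ge1$ where $f>1/2$, the result follows.
\end{proof}

For the slow matter, we use only the derivatives along spheres centered at a fast velocity.
We also need to allow a weight that vanishes on a line.

\begin{lemma}\label{lem:slow}
Let $\Lambda\ge4$.
Set $\Omega=\{S/2\le|v_*|\le3\Lambda S\}$ if $S\ge2$, and $\Omega=\{|v_*|\le3\Lambda\}$ if $S=1$.
There is an absolute constant $C$ such that, for $|v|\ge C\Lambda^2S$ and every unit vector $e$,
\[
\rho_S\le\frac C\Lambda\int_\Omega f_*\,dv_*+C\int_\Omega|z\times e|\,|\Pi(z)\nabla f_*|\,dv_* .
\]
\end{lemma}
\begin{proof}
On a John domain $G$, the improved Poincar\'e inequality \cite{dd} states that
\[
\int_G|u-u_G|\lesssim\int_G\operatorname{dist}(y,\partial G)\,|\nabla u|,
\]
where $u_G$ is the mean of $u$ and the constant depends only on the dimension and the John constant.
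We apply it to a disc $\Gamma\subset\R^2$ with a point $p$ removed, and obtain
\begin{equation}\label{eq:poincare}
\int_\Gamma|u-u_\Gamma|\lesssim\int_\Gamma|y-p|\,|\nabla u|,
\end{equation}
uniformly in $\Gamma$ and $p\in\R^2$.
The same inequality then holds on small spherical caps.

Suppose $S\ge2$, and cover $A_S$ by a bounded number of balls $B'=B(y,S/8)$ with $y\in A_S$.
Let $B''\subset\Omega$ be the ball of radius $\Lambda S$ centered at $(\Lambda+\frac12)Sy/|y|$.
The points of $B'$ lie in $B''$, at distance at least $3S/8$ from its boundary.
If $S=1$, we take $B'=A_1$ and $B''=\Omega$ instead.

Consider a sphere centered at $v$ that meets $B'$.
Since $|v|\ge C\Lambda^2S$, inside $B''$ it stays within $S/8$ of a plane that meets $B'$.
It therefore cuts from $B''$ a small cap $\Gamma$ of area at least $c\Lambda S^2$, while $\Gamma\cap B'$ has area at most $CS^2$.
On $\Gamma$ we have $|z\times e|\gtrsim|v_*-p|$, where $p$ is one of the two points $v\pm|z|e$.
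The tangential gradient of $f_*$ is $\Pi(z)\nabla f_*$, so \eqref{eq:poincare} gives
\[
\int_{\Gamma\cap B'}f_*\lesssim\frac1\Lambda\int_\Gamma f_*+\int_\Gamma|z\times e|\,|\Pi(z)\nabla f_*| .
\]
We conclude by integrating in the radius of the sphere and summing over the balls $B'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:static}]
We will use twice that, for any $y\ge0$,
\begin{equation}\label{eq:interp}
R^\gamma\sigma_Ry=\big(R^\gamma\sigma_R^{2/3}y\big)^{3/4}\big(R^\gamma\sigma_R^2\big)^{1/4}y^{1/4}.
\end{equation}
In all the integrals below, $|z|$ is comparable to $R$.

\proofpart{1}{Proof of \eqref{eq:static1}}
Let $l=n_S/S^2\lesssim S$.
If $\tilde\rho_R>c_0R^2l$, then $n_S\lesssim(S/R)^2\tilde\rho_R$ and there is nothing more to prove.
Otherwise, let $v_0$ be the barycenter of $F\one_{A_S}$.
For a unit vector $e$, the set $\{v_*\in A_S:|z\times e|\le cl\}$ has volume at most $CclS^2$, so it carries at most half of $n_S$ if $c$ is small.
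Together with Jensen's inequality, this gives
\[
\int_{A_S}F_*|z\times e|\,dv_*\gtrsim n_S\big(l+|(v-v_0)\times e|\big).
\]
We choose $e$ parallel to $\nabla f(v)$ and apply Lemma \ref{lem:fast}, and then the Cauchy-Schwarz inequality:
\[
n_S\sigma_R^{2/3}(R^2l)^{1/3}\lesssim\int_{\tilde A_R}\int_{A_S}F_*|z\times\nabla f|\lesssim R^{-\gamma}\big(\tilde D_R\,R^\gamma\tilde n_Rn_S\big)^{1/2}.
\]
Since $n_S/(R^2l)=(S/R)^2$, the claim follows from \eqref{eq:interp} with $y=n_S$.

\proofpart{2}{Proof of \eqref{eq:static2}}
By the maximality of $\rho_S$, we have $\int_\Omega f_*\lesssim\rho_S\log\Lambda$ in Lemma \ref{lem:slow}.
We fix $\Lambda$ so large that this term is absorbed, and then take $L$ large compared with $\Lambda^2$.
Thus, for $v\in\tilde A_R$ and every unit vector $e$,
\[
W(e):=\int_\Omega|z\times e|\,|\Pi(z)\nabla f_*|\,dv_*\gtrsim\rho_S .
\]
The choice $e=v/|v|$ shows that $\int_\Omega|\Pi(z)\nabla f_*|\gtrsim\rho_S/S$.
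If $|v\times e|\ge6\Lambda S$, then $|z\times e|\ge|v\times e|/2$ on $\Omega$.
In all cases, therefore,
\[
W(e)\gtrsim\frac{\rho_S}S\big(S+|v\times e|\big).
\]
Since $\tilde\rho_R\le3\rho_S\lesssim S^3$, Lemma \ref{lem:fast} applies with $l=S$ and $v_0=0$, and yields
\[
\rho_S\sigma_R^{2/3}\Big(\frac RS\Big)^{2/3}\lesssim\int_{\tilde A_R}\int_\Omega|z\times\nabla f|\,|\Pi(z)\nabla f_*| .
\]
We now write
\[
|\Pi\nabla f|\,|\Pi\nabla f_*|=\Big(\frac{F_*}F|\Pi\nabla f|^2\Big)^{1/2}\Big(\frac F{F_*}|\Pi\nabla f_*|^2\Big)^{1/2}.
\]
By the Cauchy-Schwarz inequality, the last integral is at most $CR^{-\gamma-1}(\tilde D_R\sum D_{S'})^{1/2}$, with the sum as in \eqref{eq:static2}.
We conclude by \eqref{eq:interp} with $y=\rho_S\lesssim S^3$.
\end{proof}

\section{Propagation of moments}\label{sec:moments}

In this section and the next, $f$ is a classical solution on $[0,T']\subset[0,T]$.
Unless stated otherwise, constants depend on $\gamma$, $T$ and the bounds \eqref{eq:data}, but not on $T'$ or $f$.
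We write $\itx$ for the integral over $(0,T')\times\R^3_x$.

\begin{proposition}\label{prop:moments}
For every $k$, we have $\sup_t\iint f|v|^k\,dxdv\le C_k$.
\end{proposition}

We begin with some qualitative facts.
If $f\le M\jv^{-8}$, then
\begin{equation}\label{eq:coeff}
|\abar|\lesssim M\jv^2,\qquad|b*F|+|\bbar|\lesssim M\jv,\qquad0\le\cbar\lesssim M .
\end{equation}
For a linear equation with such coefficients, $e^{Ct}\jxv^2$ and $e^{Ct}\jv^{-m}$ are supersolutions when $C$ is large.
The first one shows that the comparison principle holds for bounded functions.
For a test function $\varphi(v)$, we have
\begin{equation}\label{eq:weak}
\int Q(f)\varphi=\int f\Div(\abar\nabla\varphi)+F\,\bbar\cdot\nabla\varphi=\iint fF_*\Div_v\big[a(z)(\nabla\varphi-\nabla\varphi_*)\big].
\end{equation}
Testing the equation with $\jxv^2(1+\eta\jxv^2)^{-5}$, using Gr\"onwall's lemma and letting $\eta\to0$, we see that $\iint f\jxv^2$ is bounded on $[0,T']$.
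So is every velocity moment, because $\jv^mf\le|x|^2f+\jv^mf\one_{|x|^2\le\jv^m}$.
This justifies the conservation laws, which give the uniform bound
\begin{equation}\label{eq:energy}
\sup_t\iint f\jxv^2\,dxdv\lesssim1 .
\end{equation}

\subsection{Compensated integrability: a dispersive estimate}

We use the following theorem of Serre \cite{serre1,serre2}.
If $A$ is an integrable field of positive semidefinite $4\times4$ matrices on $\R^4$, and its row-wise divergence is a finite measure, then
\begin{equation}\label{eq:serre}
\int_{\R^4}(\det A)^{1/3}\lesssim\|\operatorname{Div}A\|_{\mathcal M(\R^4)}^{4/3}.
\end{equation}
Serre applies it to the mass-momentum tensor of a gas.
We apply it to a part of the gas, and we use the Pauli bound to estimate the determinant.

\begin{lemma}\label{lem:dispersion}
Let $0\le u\le1$ be supported in $\{|v|\le R\}$, with $\sup_t\iint u\,dxdv\le m$.
Suppose that for $\varphi=1,v_1/R,v_2/R,v_3/R$, the distribution $\int\varphi\,\cT u\,dv$ has norm at most $\cE$ in $L^1_{t,x}$.
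Then
\[
\itx\Big(\int u\,dv\Big)^2\lesssim R\,m^{1/3}(m+\cE).
\]
\end{lemma}
\begin{proof}
Let $\rho=\int u\,dv$ and let $\Sigma$ be the covariance matrix of the probability density $u/\rho$.
By Chebyshev's inequality, half of the mass of $u$ lies in an ellipsoid of volume $C\sqrt{\det\Sigma}$.
Since $u\le1$, we get $\det\Sigma\gtrsim\rho^2$.
Hence $A=\int(1,v/R)\otimes(1,v/R)\,u\,dv$ satisfies
\[
\det A=\rho^4R^{-6}\det\Sigma\gtrsim\rho^6R^{-6}.
\]
Divide the time interval into at most $1+\cE/m$ intervals $I$, on each of which the four $L^1$ norms add up to at most $4m$.
In the variables $(t,x/R)$, the divergence of $\one_IA$ has total mass at most $CR^{-3}m$, including the contributions of the endpoints of $I$.
Then \eqref{eq:serre} gives $\int_I\int\rho^2\,dxdt\lesssim Rm^{4/3}$, and we sum over the intervals.
\end{proof}

\subsection{Energy, dispersion and entropy in each shell}

Fix a large integer $j$, and a dyadic number $K\ge L$ that will be chosen large in terms of $j$.
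Constants may now depend on $j$.
We write $S\ll R$ if $KS\le R$, and $S\sim R$ if neither $S\ll R$ nor $R\ll S$.
Let $\gbar=\max(\gamma,-1)$, and define
\begin{align*}
m_R&=R^{-2}\sup_t\sum_{S\ge R}S^2\int\rho_S\,dx, &
\cF_R&=R^{-2}\itx\sum_{S\ge R}\sum_{S'\ll R}S^{\gamma+2}n_S\rho_{S'},\\
\cH_R&=R^{\gbar}\itx\rho_R^2, &
\cD_R&=\itx D_R,\\
\cN_R&=R^\gamma\itx\sigma_R\sum_{S\ll R}n_S, &
\cS_R&=R^\gamma\itx\sigma_R\sum_{S\ll R}\rho_S .
\end{align*}
Thus $m_R$ measures the particles of speed at least $R$, and $\cF_R$ the friction on them.
The quantity $\cH_R$ counts collisions at comparable speeds, while $\cN_R$ and $\cS_R$ count collisions of saturated particles with slow matter.
We abbreviate
\[
\cM_R=m_R+\cF_R,\qquad\cZ_R=\cH_R+\cN_R+R^{-1}m_R,\qquad[Y]_R=\sum_S\min\Big\{\Big(\frac SR\Big)^j,\frac SR\Big\}Y_S .
\]
If $Y_S\le S^{-k}$ for all $S$, with $1<k<j$, then $[Y]_R\lesssim R^{-k}$.
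Separating $|z|\le1$ from $|z|>1$, we also find that
\begin{equation}\label{eq:comparable}
R^{-1}\itx\iint_{A_R\times A_S}|z|^{\gamma+1}ff_*\lesssim\cH_R+\cH_S+R^{-1}m_R\qquad\text{if }S\sim R .
\end{equation}

The first estimate bounds the energy of the fast particles, together with the friction.

\begin{lemma}\label{lem:energy}
If $K$ is large enough, then for every $R$,
\begin{equation}\label{eq:A}
\cM_R\lesssim R^{-j}+[\cZ]_R .
\end{equation}
\end{lemma}
\begin{proof}
For $R=1$ this follows from \eqref{eq:energy}, so let $R\ge2$.
Write $r=|v|$, and let $\varphi$ be given by $\varphi(0)=0$ and $\nabla\varphi=\lambda(r)v$, where
\[
\lambda(r)=1-\big(1+(r/R)^j\big)^{-1/j}.
\]
Then $\varphi\lesssim R^{-j}r^{j+2}$ everywhere, and $\varphi\gtrsim r^2$ for $r\ge R$.
The function
\[
w(r)=r\lambda'(r)=\frac{(r/R)^j}{1+(r/R)^j}\,(1-\lambda(r))
\]
is comparable to $\min\{(r/R)^j,R/r\}$.
Since $a(z)v=a(z)v_*$, the kernel in the last integral of \eqref{eq:weak} is
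\[
\ell(v,v_*)=\frac{\lambda'(r)}r\,v_*\cdot a(z)v_*+(\lambda-\lambda_*)\,b(z)\cdot v_* .
\]
For $v\in A_S$ and $v_*\in A_{S'}$ with $S\sim S'$, we have $|\ell|\lesssim w(S)|z|^{\gamma+2}$.
By \eqref{eq:comparable}, these pairs contribute at most $C\sum_Sw(S)S^2\cZ_S$.

Now let $S'\ll S$, so that $r_*\le2r/K$.
We claim that
\begin{equation}\label{eq:lambda}
\lambda-\lambda_*\ge cw(r),\qquad\lambda-\lambda_*\ge\Big(1-\frac2K\Big)w(r_*),\qquad(\lambda-\lambda_*)\frac{r_*}r\le Cw(r),
\end{equation}
with $c$ and $C$ independent of $K$.
The first inequality follows by integrating $\lambda'$ over $[r/2,r]$.
For the second, put $\theta=w(r_*)/(1-\lambda_*)\in[0,1]$.
By concavity in $\theta$,
\[
\frac{\lambda-\lambda_*}{1-\lambda_*}\ge1-\big(1+((K/2)^j-1)\theta\big)^{-1/j}\ge\Big(1-\frac2K\Big)\theta .
\]
The third follows from $\lambda\lesssim w$ if $r\le R$, and from $(1-\lambda_*)r_*\le R$ if $r\ge R$.

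Such a pair contributes $fF_*\ell(v,v_*)+Ff_*\ell(v_*,v)$.
Since $b(z)\cdot v=-2|z|^{\gamma+2}(1+O(1/K))$, we deduce from \eqref{eq:lambda} that, for large $K$,
\[
\ell(v_*,v)\le-\frac12(\lambda-\lambda_*)|z|^{\gamma+2},\qquad|\ell(v,v_*)|\le C(\lambda-\lambda_*)\frac{r_*}r|z|^{\gamma+2}.
\]
We use $f\le2F+\one_{f>1/2}$ and $F_*\le f_*$.
For large $K$, the contribution of the pair is at most
\[
-\frac14(\lambda-\lambda_*)|z|^{\gamma+2}Ff_*+Cw(r)\,r^{\gamma+2}\one_{f>1/2}F_* .
\]
The last term integrates to at most $C\sum_Sw(S)S^2\cN_S$.
Finally, $\lambda-\lambda_*\gtrsim1$ when $S\ge R$ and $S'\ll R$.
Integrating \eqref{eq:weak} in $(t,x)$, we obtain
\[
R^2\cM_R\lesssim R^{-j}+\sum_Sw(S)S^2\cZ_S\lesssim R^{-j}+R^2[\cZ]_R .\qedhere
\]
\end{proof}

Next, we localize the dispersive estimate and the entropy balance.

\begin{lemma}\label{lem:local}
For every $R$,
\begin{align}
\cH_R&\lesssim R^{\gbar+1}\,\tilde m_R^{1/3}\,[\cM+\cZ]_R,\label{eq:B}\\
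\cD_R&\lesssim R^{-j}+\log(2R)\,[\cM+\cZ+\cS]_R.\label{eq:D}
\end{align}
\end{lemma}
\begin{proof}
Let $0\le\chi\le1$ be a smooth function equal to $1$ on $A_R$ and supported in $\tilde A_R$, with $|\nabla^i\chi|\lesssim R^{-i}$.

\proofpart{1}{The error terms}
Define
\begin{align*}
\cE_R&=\itx\int_{A_R}\int_{\R^3}\Big(R^{-2}|z|^{\gamma+2}fF_*+R^{-1}|z|^{\gamma+1}(fF_*+Ff_*)\Big),\\
\cE'_R&=\itx\int_{A_R}\int_{\R^3}R^{-1}|z|^{\gamma+1}ff_* .
\end{align*}
We split according to the shell $A_S$ that contains $v_*$, and use \eqref{eq:split}.
The shells $S\sim R$ are covered by \eqref{eq:comparable}.
If $S\ll R$, then $|z|$ is comparable to $R$.
These shells contribute at most $C(\cF_R+\cN_R)$ to $\cE_R$, and $C(\cF_R+\cS_R)$ to $\cE'_R$.
If $R\ll S$, then $|z|$ is comparable to $S$.
These shells contribute at most $C\cF_{KR}+C\sum_{S\ge R}(S/R)\cN_S$ to $\cE_R$, and the same with $\cS_S$ in place of $\cN_S$ to $\cE'_R$.
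Hence
\begin{equation}\label{eq:errors}
\cE_R\lesssim[\cM+\cZ]_R,\qquad\cE'_R\lesssim[\cM+\cZ+\cS]_R .
\end{equation}
By \eqref{eq:weak}, the function $u=\chi f$ satisfies the hypotheses of Lemma \ref{lem:dispersion} with radius $4R$, $m=\tilde m_R$ and $\cE\lesssim\tilde\cE_R$.
This proves \eqref{eq:B}.

\proofpart{2}{The entropy balance}
Let $s(f)=f\log f+(1-f)\log(1-f)$ and $h=s'(f)$, so that $\nabla f=F\nabla h$.
Then
\[
\int Q(f)\chi^2h=-\int\chi^2\frac{\abar\nabla f\cdot\nabla f}F+\int\chi^2\,\bbar\cdot\nabla f+\int\Big(s(f)\Div(\abar\nabla\chi^2)+hF\,\bbar\cdot\nabla\chi^2\Big).
\]
We complete the square in the first two terms, and integrate by parts in $v_*$ and then in $v$.
Their sum equals
\[
-\frac12\iint FF_*|z|^{\gamma+2}\big|\Pi(z)(\chi\nabla h-\chi_*\nabla h_*)\big|^2-\iint ff_*\Div_v\Big(\chi\big[(\chi-\chi_*)b+a\nabla\chi_*\big]\Big).
\]
The first of these terms is at most $-D_R$.
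The kernel of the second is bounded by $CR^{-1}|z|^{\gamma+1}\one_{\tilde A_R}(v)$, so it contributes at most $C\tilde\cE'_R$.
For the remaining terms, we use
\[
|s(f)|+|hF|\lesssim F\log(1/F)\lesssim F\log(2R)+R^{-j-3}.
\]
In view of \eqref{eq:energy}, they contribute at most $C\log(2R)\tilde\cE_R+CR^{-j}$.

It remains to bound the entropy itself.
Distinguishing whether or not $f\ge R^{-2j-6}\langle x\rangle^{-8}$, and using $\log\langle x\rangle\le j\log R+R^{-j}\langle x\rangle$, we get
\[
|s(f)|\lesssim f\log(2R)+R^{-j}\langle x\rangle f+R^{-j-3}\langle x\rangle^{-4}.
\]
Thus $\sup_t\iint\chi^2|s(f)|\lesssim\tilde m_R\log(2R)+R^{-j}$.
Integrating $\cT(\chi^2s(f))=\chi^2hQ(f)$ in all variables, with a cutoff in $x$ that is then removed, we obtain
\begin{equation}\label{eq:Dpre}
\cD_R\lesssim R^{-j}+\log(2R)\big(\tilde m_R+\tilde\cE_R+\tilde\cE'_R\big).
\end{equation}
Together with \eqref{eq:errors}, this gives \eqref{eq:D}.
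\end{proof}

The saturated particles are handled by Section \ref{sec:static}.

\begin{lemma}\label{lem:saturated}
For every $R$,
\begin{align}
\cN_R&\lesssim[\cH]_R+\big([\cD]_R\,[\cM+\cZ]_R\big)^{3/8}\cH_R^{1/4},\label{eq:C}\\
\frac{\cS_R}{\log(2R)}&\lesssim[\cH]_R+\sum_{S\ll R}\min\Big\{\Big(\frac SR\Big)^{5/4}\big([\cD]_R[\cD]_S\big)^{3/8}\cH_R^{1/4},\ R^\gamma S^3m_R\Big\}.\label{eq:E}
\end{align}
\end{lemma}
\begin{proof}
For \eqref{eq:C}, we integrate \eqref{eq:static1}, apply H\"older's inequality and sum over $S\ll R$.
Here we use that $R^\gamma\itx\tilde n_Rn_S\lesssim[\cM+\cZ]_R$.

For \eqref{eq:E}, choose at each $(t,x)$ the smallest $S\le2R$ at which $\rho_S$ is maximal.
Then $\sum_{S'\ll R}\rho_{S'}\lesssim\log(2R)\rho_S$, so it suffices to estimate the integral of $R^\gamma\sigma_R\rho_S$.
The points where $S\sim R$ contribute at most $C[\cH]_R$.
On the set where the choice is a given $S\ll R$, we may use either \eqref{eq:static2} and H\"older's inequality, or the bound $\rho_S\lesssim S^3$.
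\end{proof}

\subsection{Closing the estimates}

The inequalities above are homogeneous of degree one, apart from the terms $R^{-j}$ and the factor $R^{\gbar+1}\tilde m_R^{1/3}$ in \eqref{eq:B}.
By conservation of energy, this factor is at most $CR^{\gbar+1/3}$.
It decays precisely when $\gamma<-1/3$.

\begin{proof}[Proof of Proposition \ref{prop:moments}]
Let $\varepsilon=-1/3-\gbar\in(0,2/3]$.
We show that, for $2+\varepsilon\le k<j-1$,
\begin{equation}\label{eq:induction}
m_R\lesssim R^{-(k-\varepsilon)}\ \text{ for all }R\qquad\Longrightarrow\qquad m_R\lesssim R^{-k}\ \text{ for all }R.
\end{equation}
The hypothesis holds for $k=2+\varepsilon$ by \eqref{eq:energy}, and $j$ is arbitrary, so this proves the proposition.

We allow the entropy production to decay more slowly than the mass.
Set
\[
q=\frac{k-2}3>0,\qquad k'=k-\frac{2q}3=2+\frac{7q}3,
\]
and define
\[
X=\sup_R\Big\{R^k(\cM_R+\cZ_R)+R^{k'}(\cD_R+\cS_R)\Big\}.
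\]
This number is finite, by the qualitative decay of $f$ and \eqref{eq:D}.

From \eqref{eq:B} and the hypothesis of \eqref{eq:induction}, we have
\[
\cH_R\lesssim XR^{-k-q-2\varepsilon/3}.
\]
Since $\frac38(k+k')+\frac14(k+q)=k$, it follows from \eqref{eq:C} that
\begin{equation}\label{eq:Zgain}
\cZ_R\lesssim XR^{-k-\varepsilon/6}.
\end{equation}

In \eqref{eq:E}, write $S=R^\theta$ with $0\le\theta\le1$.
If $\theta\le(1+2q)/9$, the second entry of the minimum is at most
\[
CXR^{\gamma+3\theta-k}\le CXR^{-k'-\varepsilon}.
\]
Otherwise $q<4$ and $1-\theta<2(4-q)/9$.
The first entry is then at most $CXR^{-k'-\varepsilon/6+\kappa}$, where
\[
\kappa=(1-\theta)\frac{7q-4}8-\frac{5q}{12}.
\]
If $7q\le4$, clearly $\kappa\le0$.
If $7q>4$, then
\[
36\kappa\le(4-q)(7q-4)-15q=-7q^2+17q-16<0 .
\]
The sum in \eqref{eq:E} has at most $C\log(2R)$ terms, so
\begin{equation}\label{eq:Sgain}
\cS_R\lesssim XR^{-k'-\varepsilon/7}.
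\end{equation}

We insert \eqref{eq:Zgain} in \eqref{eq:A}, and then use the result and \eqref{eq:Sgain} in \eqref{eq:D}.
Since $k'<k$, this yields
\[
R^k(\cM_R+\cZ_R)+R^{k'}(\cD_R+\cS_R)\le C+CXR^{-\varepsilon/8}.
\]
Choose $R_1$ with $CR_1^{-\varepsilon/8}\le1/2$.
For $R\le R_1$, the left-hand side is bounded by a constant depending on $R_1$, because of the Pauli bound, \eqref{eq:energy} and \eqref{eq:Dpre}.
Therefore $X\le C+X/2$, which proves \eqref{eq:induction}.
\end{proof}

\section{Proof of Theorem \ref{thm:apriori}}\label{sec:pointwise}

The moments of Proposition \ref{prop:moments} are integrated in $x$, and we must turn them into pointwise bounds.
The known local estimates do not apply, since we have no uniform lower bound on $\abar$.
We use De Giorgi's method with two modifications.
The first-order terms are treated with the entropies of Kru\v zkov \cite{kruzhkov} and a barrier that moves outwards.
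The second-order errors are small wherever the diffusion is small.

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Let $M=\sup\jv^{10}f$, the supremum being over $[0,T']\times\R^6$.
By \eqref{eq:coeff} and the comparison principle, it suffices to bound $M$.
We may therefore assume that $M$ is as large as we wish.
In this proof, $C_i$ denotes any quantity of the form $C^{i+1}M^{p}$, where the exponent $p$ depends only on $\gamma$.

\proofpart{1}{The barrier}
Let $r=M^{1/200}$ and $\hat v=v/|v|$, and set
\[
d=|v|-r-t,\qquad g=\frac{e^t}{M(1+Md)^8}\quad\text{for }d\ge0 .
\]
Then
\[
\nabla g=-|\nabla g|\hat v,\qquad|\nabla g|=\frac{8g}{d+1/M},\qquad\partial_tg=g+|\nabla g| .
\]
By \eqref{eq:data}, $f_0\le g$ at $t=0$.
Since $f\le M\jv^{-10}$, on the set $\{d>0,\ f>g\}$ we have $|v|\le C_0$ and $1/g\le C_0$.

We decompose $f=f^0+f^1+f^2$, where
\[
f^0=f\one_{d\le1/M},\qquad f^1=f\one_{d>1/M,\ f\le2g},
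\]
and we let $\bbar^l$, $\cbar^l$ be the coefficients generated by $f^l$.
We claim that
\begin{align}
\partial_tg+(1-2\tau g)(\bbar^0+\bbar^1)\cdot\nabla g-(\cbar^0+\cbar^1)g&\ge0&&\text{if }d\ge0,\ 1\le\tau\le2,\label{eq:barrier}\\
y\,(\bbar^0+\bbar^1)\cdot\hat v&\le1&&\text{if }0\le d\le1/M,\ -2g\le y\le1.\label{eq:speed}
\end{align}

First, $f^1\lesssim M^{-1}r^8\jv^{-8}$.
By \eqref{eq:coeff} and $d|\nabla g|\le8g$, the terms of \eqref{eq:barrier} that involve $f^1$ are at most $CM^{-1}r^9(g+|\nabla g|)$ in absolute value.
Its contribution to \eqref{eq:speed} is at most $CM^{-1}r^9$.

Next, suppose $0\le d\le15/M$.
Then $|\bbar^0|+\cbar^0\lesssim r^4$ and $|\nabla g|\ge Mg/2$.
The kernel $b(z)\cdot\hat v$ is positive only if $v_*\cdot\hat v>|v|$.
In that case, on the support of $f^0$,
\[
|z|^2\le|v_*|^2-|v|^2\lesssim r/M .
\]
Hence $(\bbar^0\cdot\hat v)_+\lesssim(r/M)^{1/2}$.
For large $M$, these bounds give \eqref{eq:speed}, and also \eqref{eq:barrier} in this range of $d$.

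Finally, if $d\ge15/M$, then $z\cdot\hat v\ge d-1/M\ge\frac78(d+1/M)$ on the support of $f^0$.
The terms of \eqref{eq:barrier} that involve $f^0$ then add up to
\[
2\int f^0_*|z|^\gamma\big[(1-2\tau g)|\nabla g|\,z\cdot\hat v-(3+\gamma)g\big]dv_*\ge0 .
\]
This proves the claim.

\proofpart{2}{The level set estimate}
For $i\ge0$, define
\[
E_i(t,x)=\{v:\ f>(2-2^{-i})g,\ Md>1-2^{-i}\},\qquad\mu_i=|E_i|,\qquad V_i=\sup_t\int\mu_i\,dx .
\]
The sets $E_i$ decrease, and $f^2\le\one_{E_i}$ for every $i$.
Let $\nu(t,x)=\int F\jv^2dv\le C_0$ and $\theta=1+\gamma/3\in(0,1)$.
If $0\le u\le1$, then $|\cdot|^\gamma*u\lesssim\|u\|_{L^1}^\theta$.
Consequently, for $|v|\le C_0$,
\begin{equation}\label{eq:small}
|\abar|+|b*F|\le C_0\nu^\theta,\qquad|\bbar^2|+\cbar^2\le C_0\mu_i^\theta .
\end{equation}

Let $\omega_i$ be a smooth probability density supported in $[2-2^{-i},2-\frac342^{-i}]$, with $\omega_i\le C2^i$.
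Put
\begin{gather*}
\Theta_i=\int(f-\tau g)_+\,\omega_i(\tau)\,d\tau,\qquad\Phi_i=\int(f-\tau g)_+(1-f-\tau g)\,\omega_i(\tau)\,d\tau,\\
\Delta_i=g\,\omega_i(f/g)\,\abar\nabla(f/g)\cdot\nabla(f/g).
\end{gather*}
Then $-2g\Theta_i\le\Phi_i\le\Theta_i$.
The chain rule gives, on $\{d>0\}$,
\begin{equation}\label{eq:kato}
\cT\Theta_i-\Div(\abar\nabla\Theta_i)+\Div(\bbar\,\Phi_i)+\Delta_i=-\int\one_{f>\tau g}\,\cL_\tau\,\tau\omega_i(\tau)\,d\tau,
\end{equation}
where
\[
\cL_\tau=\partial_tg-\Div(\abar\nabla g)+(1-2\tau g)\bbar\cdot\nabla g-\cbar\,g(1-\tau g).
\]
By \eqref{eq:barrier} and \eqref{eq:small}, we have $\cL_\tau\ge-C_0(\nu^\theta+\mu_i^\theta)$ on $E_0$.

Let $\chi_i$ be a smooth nondecreasing function of $d$, equal to $0$ for $Md\le1-2^{-i}$ and to $1$ for $Md\ge1-2^{-i-1}$, whose first two derivatives are bounded by $C_i$.
Since $\partial_t\chi_i=-|\nabla\chi_i|$, inequality \eqref{eq:speed} gives
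\[
\Theta_i\,\partial_t\chi_i+\Phi_i(\bbar^0+\bbar^1)\cdot\nabla\chi_i\le0 .
\]
We multiply \eqref{eq:kato} by $\chi_i$ and integrate, moving all derivatives onto $\chi_i$.
Using \eqref{eq:small} for the other terms, we obtain
\begin{equation}\label{eq:level}
\sup_t\iint\chi_i\Theta_i\,dxdv+\itx\int\chi_i\Delta_i\,dv\le C_i\itx(\nu^\theta+\mu_i^\theta)\mu_i\le C_iV_i .
\end{equation}
On $E_{i+1}$ we have $\chi_i\Theta_i\ge2^{-i-2}g$, and therefore
\begin{equation}\label{eq:V}
V_{i+1}\le C_i\itx(\nu^\theta+\mu_i^\theta)\mu_i .
\end{equation}

\proofpart{3}{Gain of integrability}
We apply Lemma \ref{lem:dispersion} to $u=\chi_i\Theta_i$, with a radius $C_0$.
By \eqref{eq:kato}, \eqref{eq:coeff} and \eqref{eq:level}, we may take both $m$ and $\cE$ equal to $C_iV_i$.
Hence
\begin{equation}\label{eq:gainx}
\itx\mu_{i+1}^2\le C_iV_i^{4/3}.
\end{equation}

Let $0<\eta\le1$ and consider a point $(t,x)$ where $\nu\ge\eta$.
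Since $F\le M\jv^{-10}$, the ball of radius $\Lambda=C(M/\eta)^{1/5}$ carries $F$-mass at least $c\eta\Lambda^{-2}$.
Since $F\le1$, half of this mass is at distance at least $c\eta\Lambda^{-4}$ from any given line.
As $e\cdot a(z)e=|z|^\gamma|z\times e|^2$, we conclude that $\abar\ge C_0^{-1}\eta^{p_0}I$ on $E_0$, for an absolute exponent $p_0$.

The function $\chi_i\int_0^{f/g}\omega_i$ vanishes outside $E_i$ and equals $1$ on $E_{i+1}$.
Applying the Sobolev inequality in $v$ to it, and then \eqref{eq:level}, we get
\begin{equation}\label{eq:gainv}
\itx\one_{\nu\ge\eta}\,\mu_{i+1}^{1/3}\le C_i\eta^{-p_0}V_i .
\end{equation}
We now use \eqref{eq:V} at the index $i+1$, separating $\nu<\eta$ from $\nu\ge\eta$.
By H\"older's inequality,
\[
V_{i+2}\le C_i\Big[\eta^\theta V_i+\Big(\itx\one_{\nu\ge\eta}\mu_{i+1}^{1/3}\Big)^{3/5}\Big(\itx\mu_{i+1}^2\Big)^{2/5}+V_i^{1-\theta}\Big(\itx\mu_{i+1}^2\Big)^\theta\Big].
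\]
With \eqref{eq:gainx} and \eqref{eq:gainv}, this becomes
\[
V_{i+2}\le C_i\big(\eta^\theta V_i+\eta^{-3p_0/5}V_i^{17/15}+V_i^{1+\theta/3}\big).
\]
If $0<V_i\le1$, the choice $\eta=V_i^{1/(9p_0)}$ gives
\begin{equation}\label{eq:recursion}
V_{i+2}\le C_iV_i^{1+\alpha}
\end{equation}
for some $\alpha>0$ that depends only on $\gamma$.

\proofpart{4}{Conclusion}
The recursion \eqref{eq:recursion} implies that $V_i\to0$, provided that $V_0$ is smaller than a fixed negative power of $CM$.
On the other hand,
\[
V_0\le C_0\sup_t\iint_{|v|\ge r}f\,dxdv .
\]
By Proposition \ref{prop:moments}, the right-hand side decays faster than any power of $M$.
For large $M$, it follows that $f\le2g$ wherever $d>1/M$, and so
\[
f\le\one_{|v|\le2r}+C\jv^{-8}.
\]
If $|v|\ge r^9$, then $r^3|v|^\gamma\le1$.
In this region, the bounds \eqref{eq:coeff} thus hold with a constant in place of $M$.
We compare $f$ there with $Ce^{Ct}r^{90}\jv^{-10}$, and use $f\le1$ for $|v|\le r^9$.
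This gives $M\le Cr^{90}=CM^{9/20}$, which bounds $M$.
\end{proof}

Let us justify Remark \ref{rem:classical}.
The classical equation is invariant under $f\mapsto B^{-1}f(t/B,x/B,v)$, so we may assume that $f\le1$.
We then have $F=f$ and $n_R=\rho_R$, and \eqref{eq:split} holds with $\sigma_R$ replaced by $0$.
The inequalities \eqref{eq:A} and \eqref{eq:B} hold with $\cN_R=0$, and they prove \eqref{eq:induction} without any use of the entropy.
The present section is unchanged, except that the factors $1-\tau g$, $1-2\tau g$ and $1-f-\tau g$ become $1$.

\section{Proof of Theorem \ref{thm:existence}}\label{sec:existence}

It remains to construct solutions for a short time.
The argument is standard, and is close to those of \cite{hst,gh}; the linearization is the one used in \cite{sampaio}.
We rely on two interior estimates for the equation
\[
\cT u=\Div(A\nabla u)+B\cdot\nabla u+h\quad\text{in }(-1,0]\times B_1\times B_1,\qquad\Lambda^{-1}I\le A\le\Lambda I,\quad|B|\le\Lambda .
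\]
First, in a smaller cylinder, the $C^\alpha$ norm of a weak solution is at most $C(\|u\|_{L^2}+\|h\|_{L^\infty})$, where $\alpha$ and $C$ depend only on $\Lambda$ \cite{gimv}.
Second, suppose that $A$, $\Div A$, $B$ and $h$ are H\"older continuous.
Then their norms, $\Lambda$ and $\|u\|_{L^\infty}$ control a H\"older norm of $\nabla u$, $\nabla^2u$ and $\cT u$ in a smaller cylinder \cite{hs,im}.

\begin{lemma}\label{lem:short}
For every admissible $f_0$, there is a classical solution on $[0,T_0]$, where $T_0>0$ depends only on $\gamma$ and on an upper bound $M_0$ for $\jv^{10}f_0$.
\end{lemma}
\begin{proof}
\proofpart{1}{The approximation}
Let $J_\varepsilon$ be the convolution with a smooth probability density supported in $\{\varepsilon\le t\le2\varepsilon,\ |x|+|v|\le\varepsilon\}$.
We set $f^\varepsilon=f_0$ for $t\le0$ and $g=J_\varepsilon f^\varepsilon$, and we solve
\begin{equation}\label{eq:approx}
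\cT f^\varepsilon=\Div(\abar[g]\nabla f^\varepsilon)-(1-2g)\,\bbar[g]\cdot\nabla f^\varepsilon+\cbar[g]\,g\,(1-f^\varepsilon),
\end{equation}
where the coefficients are computed from $g$.
Because of the delay, on each successive interval of length $\varepsilon$ this is a linear equation with known smooth coefficients.
As long as $0<g<1$, the matrix $\abar[g]$ is positive definite.
The Feynman-Kac formula gives a bounded continuous solution, since the growth bounds \eqref{eq:coeff} prevent explosion.
It is smooth for $t>0$ by H\"ormander's theorem \cite{hormander}.

\proofpart{2}{Barriers}
The comparison principle gives $0\le f^\varepsilon\le1$.
By induction on the intervals, it also gives
\[
f^\varepsilon\le M_0e^{CM_0t}\jv^{-10}\qquad\text{for }t\le T_0=c/M_0,
\]
and then $f^\varepsilon\le C_m\jv^{-m}$ for every $m$, uniformly in $\varepsilon$.

For $u=f^\varepsilon$ and for $u=1-f^\varepsilon$, the function $e^{Ct}u$ is a supersolution of \eqref{eq:approx} with its last term removed.
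For any $\Lambda>1$, the function $1-e^{Ct}\jxv^2/\Lambda^2$ is a subsolution, and it is nonpositive where $\jxv\ge\Lambda$.
Hence $f^\varepsilon$ and $1-f^\varepsilon$ are bounded from below on compact sets, uniformly in $\varepsilon$.
In particular, $0<g<1$ at every stage.
Finally, the local barriers
\[
f_0(x_0,v_0)\pm\big(\eta+C_\eta(|x-x_0|^2+|v-v_0|^2+Ct)\big)
\]
show that $f^\varepsilon$ is locally equicontinuous at $t=0$.

\proofpart{3}{Interior estimates}
Let $(t,x)$ range over a compact subset of $(0,T_0]\times\R^3$.
By Step 2 and the identity $e\cdot a(z)e=|z|^\gamma|z\times e|^2$, the form $e\cdot\abar[g]e$ is comparable to
\[
e\cdot P(v)^2e:=\jv^\gamma\big(|e|^2+|v\times e|^2\big),
\]
where $P(v)$ is symmetric and positive definite.
Following \cite{css}, near a point $(t_0,x_0,v_0)$ we change variables by
\[
(t,x,v)=\big(t_0+\varrho^2t',\ x_0+\varrho^2t'v_0+\varrho^3P(v_0)x',\ v_0+\varrho P(v_0)v'\big),\qquad\varrho=c\langle v_0\rangle^{-3}.
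\]
The equation keeps its form, and its ellipticity constants and drift are now bounded independently of $v_0$.
The first interior estimate then shows that $f^\varepsilon$ is H\"older continuous near $v_0$.
The exponent does not depend on $v_0$, and the norm decays faster than any power of $|v_0|$.
Consequently, the coefficients of \eqref{eq:approx} are locally H\"older continuous, uniformly for small $\varepsilon$, and the second interior estimate applies.
By the Arzel\`a-Ascoli theorem, a subsequence of $f^\varepsilon$ converges to a classical solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
If $f$ is a classical solution on $[0,t_1]$, then $f(t_1)$ is admissible, by Definition \ref{def} and \eqref{eq:energy}.
We may thus extend $f$ by Lemma \ref{lem:short}.

Let us check that the extension is classical across $t=t_1$.
It is continuous, and the local $L^2$ energy estimate on each side shows that $\nabla f\in L^2_{loc}$.
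It is therefore a weak solution, and Step 3 above shows that its coefficients are locally H\"older continuous.
Mollifying these coefficients and using the second interior estimate, we obtain a bounded classical solution of the linear equation that they define, with initial datum $f_0$.
This solution coincides with $f$, by the comparison principle applied before and after $t_1$.

Fix $T>0$.
As long as $t_1\le T$, Theorem \ref{thm:apriori} bounds $\jv^{10}f(t_1)$ independently of $t_1$, so the length of each extension is bounded from below.
We thus pass the time $T$ after finitely many extensions, and the solution is global.
Properties 1) and 2) are part of Definition \ref{def}, and 3) was verified at the beginning of Section \ref{sec:moments}.
\end{proof}

\end{document}
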